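\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Hadamard's problem on Riemannian four-manifolds]
{A solution of Hadamard's problem for Schr\"odinger operators on Riemannian four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbf{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ga}{\gamma}
\newcommand{\Na}{\nabla}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Wres}{Wres}
\DeclareMathOperator{\wres}{wres}

\begin{document}

\begin{abstract}
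We determine all operators $\Delta+q$ on Riemannian four-manifolds whose Green function has no
logarithmic term. They are exactly the conformal Laplacians of self-dual and anti-self-dual
metrics. Equivalently, these are the only such operators for which every differential operator
composed with a parametrix has zero Wodzicki residue. No assumption on curvature, compactness or
analyticity is made.
\par\noindent Math.\ Subj.\ Class.: 53C18, 58J40, 35A08.
Keywords: Hadamard's problem, Wodzicki's residue, self-duality, complex null geodesics.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Had} Hadamard constructs the elementary solution of a second order operator and asks when
it is free of logarithms. For $P=\Delta+q$ in dimension four the solution has the form
\begin{equation}\label{had}
8\pi^2G(x,y)=\frac{u(x,y)}{\sigma(x,y)}+V(x,y)\log\sigma(x,y)+\text{smooth},
\end{equation}
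where $\sigma$ is half the squared distance. We call $P$ \emph{logarithm-free} if $V$ vanishes to
infinite order on the diagonal. The question makes sense in every signature \cite{Sch}. In
Lorentzian signature it is the question of Huygens' principle. The following results are known;
see \cite{BSW,Gu} for accounts.
\begin{itemize}
\item[i.] In dimension four a logarithm-free $P$ is the conformal Laplacian of a metric whose Bach
tensor vanishes. These are the first two of an infinite sequence of tensor conditions.
\item[ii.] In Lorentzian signature, flat space and plane waves satisfy Huygens' principle.
McLenaghan \cite{McL} proved that there are no other vacuum examples. Later classifications assume
a special algebraic type for the Weyl tensor, as in \cite{CM}. If first order terms are allowed
there are further examples \cite{CzM}.
\item[iii.] In Riemannian signature and dimension six, the logarithmic coefficient of the conformal
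Laplacian on the diagonal is a multiple of $|W|^2$ \cite{PR}. Ponge \cite{Po} extends this to one
conformal power of the Laplacian in each dimension $n\geq5$, and obtains a conformal version of
Ramadanov's conjecture: no logarithm means conformal flatness.
\item[iv.] In Riemannian signature and dimension four, the diagonal coefficient of the conformal
Laplacian is always zero. Atiyah's twistor construction of the Green function \cite{At} shows that
the whole logarithmic term is absent for self-dual metrics.
\end{itemize}

The case left by (iii) and (iv) is the converse of Atiyah's result. It does not follow from (i),
since every Einstein metric has zero Bach tensor. As far as we know it has remained open. We prove
it here.

\begin{theorem}\label{main}
Let $(M,g)$ be a smooth, connected, oriented Riemannian four-manifold, let $q\in C^\infty(M)$, and
let $G$ be a parametrix of $P=\Delta+q$. The following are equivalent.
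\begin{itemize}
\item[i.] $P$ is logarithm-free.
\item[ii.] $\Wres(AG)=0$ for every compactly supported differential operator $A$.
\item[iii.] $q=\Sc/6$, and either $W^+\equiv0$ or $W^-\equiv0$.
\end{itemize}
\end{theorem}

The new implication is (i)$\Rightarrow$(iii). We do not expand the higher tensor conditions.
Instead we express their totality as one rational identity along each complex null geodesic, in
LeBrun's contact manifold of null geodesics \cite{LeB}. The identity persists on the Zariski
closure of the geodesic. If neither $W^+$ nor $W^-$ vanishes, this closure contains conjugate
points, where the poles of the identity must cancel. That cancellation is incompatible with the
absence of real null vectors. Two ideas here have precedents. Friedlander \cite{Fr} showed that
waves without tail in flat space have degenerate caustics. Cancellation of poles underlies the
locus equations for Huygens potentials \cite{CFV}.

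Section~\ref{notations} fixes the language and relates $V$ to the residue. In
Section~\ref{twopoint} we derive the identity, and in Section~\ref{closure} we extend it to the
Zariski closure. Section~\ref{conics} shows that this closure must be a curve, and
Section~\ref{tangencies} that it cannot be one. Theorem~\ref{main} is proved in
Section~\ref{final}.

\section{Notations and conventions}\label{notations}

We write $\Delta=-\Na^a\Na_a$, $\Sc$ for the scalar curvature, and $W^\pm$ for the halves of the
Weyl tensor. In \eqref{had}, $u$ is the square root of the van Vleck determinant, and $P$ acts on
the variable $x$. We use two classical facts \cite{Had,Gu}. They are universal identities, so they
hold in every signature.
\begin{itemize}
\item[(H1)] $P(u/\sigma)=(Pu)/\sigma$, and $Pu=q-\Sc/6$ on the diagonal. The operator is
logarithm-free if and only if the Taylor series of $Pu$ is divisible by $\sigma$. For analytic
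data this means that $Pu$ vanishes on the complex cone $\sigma=0$.
\item[(H2)] If $P$ is logarithm-free, then $q=\Sc/6$ and the Bach tensor is zero.
\end{itemize}

\subsection{Why $\Wres(AG)$?}
The residue density \cite{Wo} of a classical pseudo-differential operator is a fixed nonzero
multiple of the logarithmic coefficient of its kernel on the diagonal (see \cite{Po}). As in
\cite{Con,Ug}, inserting an arbitrary function recovers the density from the trace, and a
conformally covariant operator then yields a local conformal invariant.

\begin{lemma}\label{residue}
Conditions {\rm(i)} and {\rm(ii)} of Theorem~\ref{main} are equivalent. For $q=\Sc/6$ they depend
only on the conformal class.
\end{lemma}

\begin{proof}
The coefficient of $\log\sigma$ in the kernel of $AG$ is $A_xV$. So $\Wres(fAG)$ is a fixed nonzero
multiple of $\int f(y)(A_xV)(y,y)\,dy$, and $f$ and $A$ are arbitrary. A conformal change
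multiplies $G$ on both sides by positive functions, which preserves (ii).
\end{proof}

\subsection{Null geodesics}
Suppose $g$ is analytic. Let $\bbM$ be a small geodesically convex complexification of a
neighborhood of a point, stable under complex conjugation. Let $F$ be the six-dimensional bundle of
null directions of $\bbM$. By \cite{LeB}, the null geodesics form a five-dimensional complex
contact manifold $\cN$, and $F\to\cN$ is a submersion with connected fibers. The contact hyperplane
$H_\ga$ consists of the Jacobi fields orthogonal to $\ga$, modulo those tangent to $\ga$. Its
symplectic form $\omega$ is the Wronskian.

The geodesics through $x$ form a Legendrian surface $\Sigma_x$, the \emph{sky} of $x$. Its tangent
plane $L_x\subset H_\ga$ consists of the fields vanishing at $x$. The sky is the quadric of null
directions $\nu$ at $x$. It carries two families of lines, the $(+)$-lines and the $(-)$-lines. A
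non-null vector $X$ cuts out a smooth conic $X^\perp\subset\Sigma_x$. Conjugation fixes no point
and no line of a real sky, because $g$ is positive definite.

The Lagrangian planes of $H_\ga$ form a smooth quadric threefold $\bbQ\subset\bbP^4$. The planes
that meet a given one form a tangent hyperplane section, called its \emph{cone}. Two planes are
\emph{conjugate}, or \emph{partners}, if they meet in exactly one line $k$, their
\emph{direction}.

The derivative of a curve $L_s$ in $\bbQ$ is the quadratic form
\begin{equation}\label{deriv}
L_s'(k,k)=\omega(k,k'),\qquad k(s)\in L_s .
\end{equation}
The curve is \emph{nondegenerate} if this form has rank two. It then has two \emph{null} directions
$k_\pm(s)$. They trace contact curves in $\bbP(H_\ga)$, and $k_\pm'\notin L_s$. If the curve lies
in the cone of $L$, then \eqref{deriv} shows that $L\cap L_s$ is null, so $L$ is the line traced by
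$k_+$ or by $k_-$. In particular the curve lies in at most two cones. We call it \emph{twisted} if
it lies in none.

For the curve $L_{\ga(s)}$, the form $L'$ is proportional to the metric of $\nu^\perp/\nu$. Let
$m_\pm$ be the null vectors of this plane, and put $\Psi_\pm=W(\nu,m_\pm,\nu,m_\pm)$. These are the
quartic forms of $W^\pm$. If $W^\pm(x)\neq0$, the zeros of $\Psi_\pm$ on $\Sigma_x$ form finitely
many lines. By Jacobi's equation, $k_\pm$ traces a line exactly when $\Psi_\pm$ vanishes along
$\ga$. Hence $L_{\ga(s)}$ is twisted exactly when $\Psi_+\Psi_-\not\equiv0$ on $\ga$.

\emph{Generic} always means outside a countable union of proper analytic subsets. Generic real
points of $\bbM$ exist, by Baire's theorem.

\section{A two-point function of skies}\label{twopoint}

In a suitable Darboux chart of $\cN$, finitely many Legendrian germs through $\ga$ are the $1$-jet
graphs of functions $S(p)$, $p\in\bbC^2$. For a family $S(y;p)$, a tangent vector $\delta$ at $y$
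gives a function $\delta S$ of $p$. For the skies, $d_xS(x;p)$ is the null covector of the
geodesic. The functions $\delta S$ are then the sections of $\mathcal O(1)$ on the quadric, and we
call them \emph{linear}.

\begin{definition}
A family $S(y;p)$ is \emph{regular} if $y$ ranges over a four-manifold and each map
$p\mapsto[d_yS]$ is an immersion into a smooth quadric.
\end{definition}

These quadrics define a conformal structure on the parameter space, and $S$ is a complete integral
of its eikonal equation. By Jacobi's theorem the members of a regular family are locally the skies
of that structure. We define the \emph{amplitude}
$$
a=(\det h)^{1/4},\qquad h_{ij}=\langle\partial_i\,d_yS,\ \partial_j\,d_yS\rangle,\qquad
\partial_i=\partial/\partial p_i .
$$
The functions $\partial_iS$ are constant along the rays of $S$, and $h$ is the inverse metric of a
cross-section in these coordinates. So $a$ satisfies the transport equation
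$2\Na S\cdot\Na a=(\Delta S)a$. The \emph{jet} of a member at $\ga$ is
$$
z=(Q,C,D,\alpha,\beta)=(\partial^2S,\ \partial^3S,\ \partial^4S,\ \partial\log a,\
\partial^2\log a)\in\bbC^{17}.
$$
Here $Q$ is the tangent plane, in an affine chart of $\bbQ$.

For two jets $z,\tilde z$, form the differences of $Q,C,D$ and the sums of $\alpha,\beta$, and
denote them by the same letters. With $(Q^{ij})=Q^{-1}$, put
\begin{multline}\label{E}
E(z,\tilde z)=\tfrac12Q^{ij}(\beta_{ij}+\alpha_i\alpha_j)-\tfrac12Q^{ij}Q^{kl}\alpha_iC_{jkl}
-\tfrac18Q^{ij}Q^{kl}D_{ijkl}\\
+\bigl(\tfrac18Q^{ij}Q^{kl}Q^{mn}+\tfrac1{12}Q^{il}Q^{jm}Q^{kn}\bigr)C_{ijk}C_{lmn}.
\end{multline}
This is the coefficient of $1/\lambda$, relative to the leading term, in the formal Laplace
expansion of $\int e^{-\lambda(S-\tilde S)}a\tilde a\,dp$ \cite[Section 7.7]{Ho}. It is unchanged
by a change of variables, if the Jacobian is absorbed in the amplitude. Suppose the phase is
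$f(p_1)+p_2^2/2$ and the amplitude is $A$ on $p_2=0$. Then, up to terms bounded with the amplitude
jets, $E$ equals
\begin{equation}\label{E1}
\frac{A''}{2Af''}-\frac{A'f'''}{2Af''^2}-\frac{f''''}{8f''^2}+\frac{5f'''^2}{24f''^3}.
\end{equation}

\begin{proposition}\label{identity}
Let $x\neq y$ be nearby points of a null geodesic, with jets $z_x,z_y$. Along the geodesic,
$$
2\,\Na S\cdot\Na_xE(z_x,z_y)=\frac{Pa}{a}(x;p)-\frac{Pu}{u}(x,y).
$$
\end{proposition}

\begin{proof}
Choose $a_1$ with $2\Na S\cdot\Na(a_1/a)=-Pa/a$. Then
$P\bigl(e^{-\lambda S}(a+a_1/\lambda)\bigr)=e^{-\lambda S}O(1/\lambda)$. Multiply by
$e^{\lambda S(y;p)}a(y;p)$ and expand the integral over $p$. The result is a constant times
$\lambda^{-1}e^{-\lambda\varphi}(U+U_1/\lambda+\cdots)$. Here $\varphi$ is the critical value of
$S(x;p)-S(y;p)$, and
$$
U=a(x;p)\,a(y;p)\,(\det Q)^{-1/2},\qquad U_1/U=E+a_1/a
$$
at the critical point. The expansion commutes with differentiation in $x$. Hence $\varphi$ solves
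the eikonal equation, $U$ solves the transport equation, and
$2\Na\varphi\cdot\Na(U_1/U)=-PU/U$. The critical point is constant along the geodesic. So it
remains to show that $PU/U=Pu/u$ on the cone $\varphi=0$.

We have $P(U/\varphi)=(PU)/\varphi$. Together with (H1), this shows that the polar parts of
$U/\varphi$ and $u/\sigma$ obey the same transport equation. Their ratio is therefore constant
along each ray. At affine distance $\varepsilon$ from $y$ we have $Q\sim-\varepsilon h$, so
$U\sim\pm1/\varepsilon$, while $d\sigma=\varepsilon\,d\varphi$. Thus the ratio is $\pm1$, and
$U/\varphi\mp u/\sigma$ is holomorphic. Apply $P$ and compare poles.
\end{proof}

\subsection{The half conformally flat case}
For completeness we recover the known direction.

\begin{proposition}\label{sufficient}
If $g$ is analytic, $W^+\equiv0$ and $q=\Sc/6$, then $P$ is logarithm-free.
\end{proposition}

\begin{proof}
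There is a three-parameter family of totally null surfaces \cite{AHS}. Write it as
$w_j(x;\zeta)=\text{const}$, $j=1,2$. Then $S=w_1+\eta w_2$ is a complete integral with
$p=(\zeta,\eta)$. We have $h_{\eta\eta}=0$ and
$h_{\zeta\eta}=\langle\partial_\zeta dw_1,dw_2\rangle$, so $a$ does not depend on $\eta$.

The difference of two phases is $f_1(\zeta)+\eta f_2(\zeta)$. At the critical point both $f_j$
vanish, and $f_2'\ne0$. In the variables $v_1=f_2$ and $v_2=\eta+f_1/f_2$ the phase is $v_1v_2$,
and the amplitude depends only on $v_1$. Hence $E=0$. By Proposition~\ref{identity}, $Pu/u$ does
not depend on $y$ along the geodesic. It vanishes at $y=x$, so $Pu=0$ on the cone.
\end{proof}

\section{The Zariski closure of a null geodesic}\label{closure}

From here to the end of Section~\ref{tangencies} we assume that \emph{$g$ is analytic, $P$ is
logarithm-free, and neither $W^+$ nor $W^-$ vanishes identically}. We seek a contradiction.

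Let $Y_\ga\subset\bbQ$ be the Zariski closure of the curve $L_{\ga(s)}$. In a chart, let
$Z_\ga\subset\bbC^{17}$ be the Zariski closure of the curve of jets. The polynomials of a given
degree that vanish on these curves form the kernel of a matrix of Taylor coefficients, which is
holomorphic in $\ga$. Finitely many degrees suffice, by Hilbert's basis theorem over the field of
meromorphic functions. So $Y_\ga$ and $Z_\ga$ are the generic fibers of irreducible analytic
varieties $\cY$ and $Z$.

The variety $\cY$ is proper over $\cN$ and stable under conjugation. By Chow's theorem, a
meromorphic identity on $\cY$ that holds on an open part of $F$ holds everywhere. Put
$r=\dim Y_\ga$ for generic $\ga$. The generic curve $L_{\ga(s)}$ is twisted.

\subsection{Partners in a subvariety}

\begin{lemma}\label{partners}
Let $Y$ be the Zariski closure of a twisted curve, and $L$ a generic point of the curve. One of the
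following holds.
\begin{itemize}
\item[a.] $\dim Y\ge2$, and a generic direction in $L$ is the direction of a partner that is
generic in $Y$.
\item[b.] $Y$ is a smooth hyperplane section. There are exactly two conjugate directions $k_1,k_2$.
They are non-null and orthogonal, they belong to generic partners, and
$T_LY=\{Q:Q(k_1,k_2)=0\}$.
\item[c.] $Y$ is a curve, and all partners are generic. A direction is null for $L$ if and only if
it is null for the partner. If all conjugate directions are null, then $Y$ is smooth of degree $6$
or $10$, and each of $k_+,k_-$ belongs to exactly one or exactly two partners, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
A direction in $L$ corresponds to a line of $\bbQ$ through $L$. If $Y=\bbQ$, (a) is clear. A
surface in $\bbQ$ is cut out by a hypersurface of some degree $m$, and a generic line of $\bbQ$
meets it in $m$ distinct generic points. This gives (a) for $m\geq2$. For $m=1$ the section is
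smooth, since it is not a cone. It is then equivalent to $Q_{12}=0$, and (b) follows.

Let $Y$ be a curve. Its partners move with $L$, because $Y$ lies in no cone. For a moving conjugate
pair $L_s,L_t$, \eqref{deriv} gives $L_s'(k,k)\,ds=L_t'(k,k)\,dt$. This proves the assertion about
null directions.

Suppose now that all conjugate directions are null. A conic lies in a cone, so $\deg Y\geq3$. The
lines $\bbP(L)$, $L\in Y$, therefore sweep out an irreducible ruled surface of degree $\deg Y$. The
curves traced by $k_\pm$ are contact curves and are not lines. So they are not planar, and their
degrees satisfy $e_\pm\geq3$. Let $\mu_\pm$ be the number of generators through a generic point $k$
of these curves. Each such generator gives a smooth sheet, with tangent plane the contact plane
$k^\perp$.

We count the intersections of $Y$ with the cone of $L$. The point $L$ counts twice. So does each
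partner. Indeed, write $L=\langle k,w\rangle$ and $L_t=\langle k(t),n(t)\rangle$ with $k(0)=k$.
The determinant of $\omega$ between these planes is
$\pm\omega(k',w)\,\omega(n,k')\,t^2+O(t^3)$, and $k'$ lies in neither plane. Hence
$\deg Y=2m-2$, where $m=\mu_++\mu_-$.

A generic plane section of the ruled surface is irreducible, of arithmetic genus $(2m-3)(m-2)$. A
point with $\mu$ mutually tangent branches lowers the genus by at least $\mu(\mu-1)$. We
distinguish two cases.

Suppose $k_+$ and $k_-$ trace the same curve, of degree $e$, so that $\mu_\pm=\mu\geq2$. The plane
$k^\perp$ meets this curve at least three times at $k$, and once more on each of the $\mu$
generators. So $e\geq\mu+3$, and
$$
(\mu+3)\mu(\mu-1)\leq(4\mu-3)(2\mu-2).
$$
This forces $\mu=2$ or $3$, with equality.

Suppose they trace different curves, with $\mu_+\geq\mu_-$. The same planes give
$e_\pm\geq\mu_\mp$, and
$$
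e_+\mu_+(\mu_+-1)+e_-\mu_-(\mu_--1)\leq(2m-3)(m-2).
$$
If $\mu_-\geq4$, the left side is at least $2m^2-4m$, which is too large. If $\mu_+\geq3$ and
$\mu_-=1,2,3$, the left side exceeds the right by at least $\mu_+^2-1$, $\mu_+^2-2\mu_+$,
$\mu_+^2-2\mu_+-3$, respectively. The pairs $(2,1)$ and $(2,2)$ also fail, and $(1,1)$ gives a
conic. Only $(3,3)$ remains, again with equality.

Equality leaves room for no other singular point of the plane section. A singular point of $Y$
would give a multiple generator, so $Y$ is smooth.
\end{proof}

\subsection{Cancellation of poles}
By (H1) and Proposition~\ref{identity}, $E(z_x,z_y)$ is the sum of a function of $x$ and a function
of $y$. Therefore
\begin{equation}\label{four}
E(z,\tilde z)=E(z,\tilde w)+E(w,\tilde z)-E(w,\tilde w)
\end{equation}
for any four jets of $Z_\ga$, whenever the terms are defined. For generic $\ga$ we can choose
$w,\tilde w$ on the twisted curve so that the three determinants on the right are nonzero. Thus
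\emph{$E$ is locally bounded on $Z_\ga\times Z_\ga$}. We also need this over special geodesics.

\begin{definition}
A family $S(y;p)$, with holomorphic functions $\alpha,\beta$ of $(y,p)$, is \emph{admissible} if
the map $(y,p)\mapsto\ga$ is a submersion, the jets over generic $\ga$ lie in $Z_\ga$, and each
point of a fiber lies on a curve in that fiber whose tangent planes form a nondegenerate curve.
\end{definition}

By continuity, \eqref{four} holds for jets of admissible families over every $\ga$. It then holds
on the Zariski closures of their fibers. Choose $\tilde w$ near $z$ in the family of $z$, and $w$
near $\tilde z$ in the family of $\tilde z$. Since a nondegenerate curve lies in at most two cones,
the three determinants can be made nonzero. So \emph{$E$ is locally bounded on pairs from two
admissible families}. It is also locally bounded on the closures of their fibers, if these fibers
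are twisted curves.

For conjugate jets with direction $k$, fix a basis $k,n$ of the $p$-plane and put
$$
b=Q(n,n),\qquad c=C(k,k,n),\qquad d=D(k,k,k,k).
$$

\begin{lemma}\label{poles}
Let $z,\tilde z$ be conjugate. If $E$ is bounded along a path tending to $(z,\tilde z)$, then
\begin{equation}\label{cubic}
C(k,k,k)=\tilde C(k,k,k).
\end{equation}
If moreover $\det(Q-\tilde Q)$ has a simple zero along the path, then
\begin{equation}\label{quartic}
(b-\tilde b)(d-\tilde d)=3(c-\tilde c)^2.
\end{equation}
Both identities also hold for two conjugate Legendrians that meet along a curve. That curve is
$p_2=-\frac{c-\tilde c}{2(b-\tilde b)}\,p_1^2+O(p_1^3)$.
\end{lemma}

\begin{proof}
Diagonalize the difference of the $Q$'s along the path as $\mathrm{diag}(\varepsilon,b_0)$. In
\eqref{E}, the coefficient of $\varepsilon^{-3}$ is $\frac5{24}C_{111}^2$. This gives
\eqref{cubic}. For a simple zero it follows that $C_{111}=O(\varepsilon)$. The coefficient of
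$\varepsilon^{-2}$ is then $\frac38C_{112}^2/b_0-\frac18D_{1111}$, which gives \eqref{quartic}. For
the last assertions, eliminate $p_2$ from the difference of the phases. The remaining function of
$p_1$ is zero; write out its terms of degrees three and four.
\end{proof}

\begin{lemma}\label{isolated}
If two members of admissible families have tangent planes that meet nontrivially at $\ga$, then
$\ga$ is not an isolated point of their intersection. If the planes are conjugate, the members
meet along a smooth curve tangent to the direction.
\end{lemma}

\begin{proof}
Fix the second member, and let $f(y;p)$ be the difference of the phases. By submersivity, we can
restrict to three parameters so that $f=\partial f=0$ has a unique solution $y(p)$ for each nearby
$p$. The kernel of $dy(p)$ is the kernel of the Hessian of $f$.

If $\ga$ were isolated, the map $p\mapsto y(p)$ would be finite and ramified. It is immersive on
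its ramification curve at a generic point of that curve. Moving to such a point, we may assume
that the critical point is isolated and of corank one. So $f=p_1^{j+1}+p_2^2/2$ in suitable
coordinates, with $j\geq2$.

For $p=(t,0)$ the parameter $y(p)$ moves by $O(t^j)$. The splitting lemma with parameters and
\eqref{E1} then give
$$
E=\frac{(j-1)(2j+1)}{24\,j(j+1)}\,t^{-j-1}+O(t^{-j}).
$$
This is unbounded, a contradiction. In the conjugate case, the splitting lemma now gives
$f=p_2^2/2$.
\end{proof}

\begin{lemma}\label{leaves}
The variety $\cY$ has a meromorphic foliation whose leaves are lifts of Legendrians and include the
skies. Near a generic point the leaves form an admissible family of dimension $3+r$. If $r=1$, this
family is regular, and every regular family with tangent planes in $\cY$ is admissible with its own
amplitude.
\end{lemma}

\begin{proof}
For a sky and $v\in L$, the vector $(v,C(v,\cdot,\cdot))$ is tangent to $\cY$. So this holds on
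$Z$. Let $\delta C$ be the difference of the cubic terms of two jets of $Z_\ga$ over the same
generic plane. Then $\delta C(v,\cdot,\cdot)\in T_LY_\ga$ for all $v$.

In case (c) of Lemma~\ref{partners}, this says $\delta C(v,\cdot,\cdot)=\tau(v)L'$ for a linear
form $\tau$. Since $\delta C$ is symmetric and $L'$ has rank two, $\tau=0$. In cases (a) and (b),
\eqref{cubic} makes $\delta C$ vanish on every conjugate direction. This suffices in case (a). In
case (b) we also have $\delta C(k_1,k_2,\cdot)=0$. So $\delta C=0$ in every case, and $C$ is a
meromorphic function on $\cY$.

The plane field $(v,C(v,\cdot,\cdot))$ is integrable, and $D$ is the derivative of $C$ along it,
because both statements hold on $F$. A local section of $Z\to\cY$ makes the leaves admissible.

Let $r=1$. The contact form pulls back to $d_yS$ on $\cY$. Its Lie derivatives along the leaves
are the forms $\partial^I d_yS$, which are therefore meromorphic. The condition that $[d_yS]$ lie
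on a quadric, and then the values of $\alpha$ and $\beta$, are $GL_4$-invariant rational
expressions in these forms. So regularity and the formula for the amplitude extend from $F$ to
$\cY$. Finally, a regular family with planes in $\cY$ fills an open part of $\cY$. It consists of
leaves, by the uniqueness of $C$ shown above.
\end{proof}

\section{Conjugate families and conics}\label{conics}

\begin{lemma}\label{canal}
Let $\Sigma_x$ belong to a regular admissible family, and let $\Lambda$ belong to an admissible
family. Suppose they are conjugate at $\ga$, with a direction $k$ that is non-null for $x$.
\begin{itemize}
\item[i.] Near $\ga$, $\Lambda$ consists of the null geodesics orthogonal to a non-null curve
through $x$. If $X$ is its tangent, $\Lambda\cap\Sigma_x$ is an arc of the conic $X^\perp$.
\item[ii.] Suppose $\Sigma_x$ is a generic leaf, and let $\cV_x$ be the $(3+r)$-dimensional space
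of functions $\delta S$ for the family of all leaves. Each element of $\cV_x$ agrees on this arc
with a linear function.
\end{itemize}
\end{lemma}

\begin{proof}
Since $k$ is non-null, the determinant has a simple zero along $\ga$. So each nearby geodesic of
$\Lambda$ has a unique nearby conjugate point. By Lemma~\ref{isolated}, the map from $\Lambda$ to
this point has rank at most one.

A Jacobi field in $T_\ga\Lambda$ outside $k$ has a nonzero value at $x$ modulo $\nu$. This value is
orthogonal to $k$, hence non-null. So the rank is one and the image is a non-null curve. The
geodesics of $\Lambda$ are orthogonal to it because $\Lambda$ is Legendrian. This proves (i).

For (ii), consider the pairs formed by a nearby leaf and a point where it is conjugate to
$\Lambda$. They form a manifold of dimension $r+1$. Its projection to the space of leaves has
constant rank $r$, by Lemma~\ref{isolated}. The functions $\delta S$ tangent to the image vanish on
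the arc. So the restrictions of $\cV_x$ to the arc span at most three dimensions, and the linear
functions already span three.
\end{proof}

\begin{proposition}\label{curve}
$r=1$.
\end{proposition}

\begin{proof}
Suppose $r\geq2$, and take $x$ real and generic. Then $\cV_x$ contains a function that is not
linear. Elements of $\cV_x$ are determined by their $2$-jets at a generic point $\nu$, since leaves
are determined by their tangent planes.

\emph{Case} (a). A generic pair $(\nu,k)$ lies on an arc as in Lemma~\ref{canal}. Subtracting a
linear function, we find $\xi\in\cV_x$ that vanishes to second order at $\nu$, with
$\partial^2\xi(k,k)=0$ and $\partial^2\xi(k,\cdot)\neq0$. On the arc, $\xi$ is a quadratic
polynomial with a triple zero, so it vanishes. Thus the arc is the branch of $\{\xi=0\}$ tangent to
$k$, and it depends only on $(\nu,k)$.

By Lemma~\ref{poles} its curvature is an algebraic function of $(\nu,k)$ on the compact sky. It is
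therefore rational. The conics solve a rational second order equation, and their vectors $X$ fill
an irreducible surface in $\bbP(T_x\bbM)$.

The vectors whose conics pass through $(\nu,k)$ form a line tangent to the null quadric. A generic
such line meets the surface in only one point, by uniqueness of solutions. The intersection is
transversal, because the tangent lines to the quadric from a generic point of the surface span
$\bbP^3$. So the surface is a plane $T^\perp$. It is stable under conjugation, so $T$ is real and
not null.

The part of the sky where $T\cdot\nu\neq0$ is the complex unit sphere, and our conics are its great
circles. Lemma~\ref{canal}(ii) says that each $\xi\in\cV_x$ satisfies $\xi'''+\xi'=0$ along them.
Hence the symmetrization of $\Na(\Na^2\xi+\xi g)$ vanishes. On the unit sphere this tensor is
already symmetric. So $\Na^2\xi+\xi g$ is parallel, and thus a constant multiple of $g$. Then $\xi$
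is linear, a contradiction.

\emph{Case} (b). The integral curves of $k_1$ and $k_2$ are two orthogonal families of conics.
Orthogonality of conics means $X_1\cdot X_2=0$. So the two families span planes $\Pi$ and
$\Pi^\perp$ of $T_x\bbM$. This pair of planes is stable under conjugation. If $\Pi$ were
degenerate, $\Pi\cap\Pi^\perp$ would be a real null line. So $\Pi$ is nondegenerate, and we can
choose the chart so that
$$
d_xS=(\cos p_1,\ \sin p_1,\ i\cos p_2,\ i\sin p_2).
$$
The amplitude is then constant, and the conics are the coordinate curves.

Linear functions have zero mixed derivative. By the description of $T_LY$, so does every
$\xi\in\cV_x$. Together with Lemma~\ref{canal}(ii), this shows that $\cV_x$ is spanned by the
linear functions and $1$. Take the origin at a generic point. Let $z_\varepsilon$ be a curve in
$Z_\ga$ through the jet $z_0$ of the sky, in the direction $\xi=2-\cos p_1-\cos p_2$. Then
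\eqref{E} gives $E(z_\varepsilon,z_0)=1/(4\varepsilon)+O(1)$, which is unbounded.
\end{proof}

\subsection{The root of a conic}
From now on $r=1$. Take two regular admissible families, with parameter spaces $M_0$ and $M_1$,
near a generic conjugate pair with non-null direction. By Lemma~\ref{canal}, the conjugate pairs
$(x,y)$ form a five-manifold $\cK\subset M_0\times M_1$, which submerses onto both factors. Each
pair has a tangent vector $X$ at $x$ and a tangent vector $\tilde X$ at $y$. When $y$ moves along
$\tilde X$ with $x$ fixed, $X$ changes with some derivative $X'$.

\begin{lemma}\label{root}
On the conic $X^\perp$, the function $X'\cdot\nu$ is nonzero and has a double zero, which we call
the \emph{root}. The members of the second family extend along the whole conic. They remain regular
and admissible at every point other than the root.
\end{lemma}

\begin{proof}
Choose the chart so that the common arc is $p_2=0$, and so that the linear functions of $x$
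restrict on it to the polynomials of degree at most two in $p_1$. The linear functions of $y$
restrict to the same space, since $\delta S_x=\delta S_y$ on the arc for $\delta$ tangent to $\cK$.
Write
$$
S_x-S_y=\tfrac12\,b\,p_2^2+\cdots,\qquad XS_x=f_0\,p_2+\cdots,\qquad
\tilde XS_y=f_1\,p_2+\cdots,
$$
where $b,f_0,f_1$ are nonvanishing functions of $p_1$. Put $A=a_xa_y/\sqrt b$ on the arc.

Move $x$ by $\varepsilon$ so that the reduced phase becomes
$\varepsilon(p_1-t)^2+O(\varepsilon^2)$, with a double zero near $t$. By \eqref{E1},
$E=A''(t)/(4\varepsilon A(t))+O(1)$. Since $E$ is bounded, $A$ is a polynomial of degree at most
one.

For a quadratic parametrization of a conic, $h_{11}$ is constant. Hence $\det h$ is a constant
times $f_0^2$. So $a_x^2$ is proportional to $f_0$, and likewise $a_y^2$ to $f_1$. When $y$ moves
by $\varepsilon\tilde X$, the common arc moves to $p_2=\varepsilon f_1/b$, to first order. The new
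arc is the zero set of $(X+\varepsilon X')S_x$. Therefore
$$
X'S_x=-f_0f_1/b=\text{const}\cdot A^2 .
$$
This proves the first assertion. By symmetry, $\tilde X'S_y$ is also a nonzero multiple of $A^2$.

Let $\hat\cK$ be the bundle of these conics over $\cK$. It maps to the bundles of null directions
of $M_0$ and of $M_1$. Both maps are locally invertible exactly where $A\neq0$. Extend the member
$y$ as the surface of all null geodesics of $M_0$ orthogonal to its curve. Then $d_yS$ is given by
the second map, by analytic continuation. So the extended family is regular away from the root. Its
tangent planes remain in $\cY$, and Lemma~\ref{leaves} applies.
\end{proof}

The vectors $X$ that arise from non-null partners of a generic sky $\Sigma_x$ fill an algebraic
curve $\Gamma_x\subset\bbP(T_x\bbM)$, possibly empty or reducible. Indeed, the conjugate pairs form
a variety that is proper over $\bbM$, and $X$ is meromorphic on it by Lemma~\ref{poles}. For real
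$x$ the curve $\Gamma_x$ is stable under conjugation. With the normalization $X\cdot X=1$,
Lemma~\ref{root} says that
\begin{equation}\label{nullcurve}
X'\cdot X'=0\quad\text{along }\Gamma_x,
\end{equation}
and that the root is the direction $X'$.

\section{Tangencies}\label{tangencies}

\subsection{Null directions}

\begin{proposition}\label{nonempty}
$\Gamma_x$ is not empty.
\end{proposition}

\begin{proof}
Otherwise all conjugate directions are null. By Lemma~\ref{partners}(c), the generic $Y_\ga$ is
smooth of degree at most $10$, and $k_+$ belongs to one or two partners.

By Lemma~\ref{isolated}, such a partner $\Lambda$ meets the sky along a $(+)$-line $\bbP(\Pi)$,
where $\Pi$ is a totally null plane. So $\Lambda$ is swept out by a curve
$(x(\tau),\Pi(\tau))$ of $(+)$-lines. As $\Lambda$ is Legendrian, $X=x'$ lies in $\Pi$.

At $\nu\in\Pi$, describe the elements of $k_+^\perp/k_+$ by the value and the derivative of a
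Jacobi field. The tangent plane of $\Lambda$ is then $(X\bmod\nu:\Pi')$, where $\Pi'$ is the
covariant derivative of $\Pi$. The plane $(1:0)$ is $\langle k_+,k_+'\rangle$, which is not a
partner. So we may normalize $\Pi'=1$. Each partner is thus described, along the whole line, by a
vector $X\in\Pi$. The sky itself is described by $X=0$. The planes given by two distinct vectors
coincide at exactly one point of the line, namely at the direction of their difference.

Select the sky and its partner if there is one partner, and the two partners if there are two. This
marks one point on each generic $(+)$-line, rationally on each sky and compatibly with conjugation.
The marked points form a hypersurface $N\subset F$. On a generic real sky they do not lie on a
$(-)$-line, since that line would be fixed by conjugation. Hence $\Psi_+\Psi_-\neq0$ at a generic
point of $N$.

Near such a point, let $L_1(s),L_2(s)$ be the two selected planes along a geodesic. Both contain
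$k_+(s)$ and not $k_+'(s)$, so both curves are nondegenerate. An equality $L_1(s)=L_2(\tilde s)$,
with $\tilde s$ near $s$, forces $\tilde s=s$. Otherwise this plane would be a short secant of the
curve $k_+$, and so close to $\langle k_+,k_+'\rangle$. Thus over a generic $\ga$ they are distinct
arcs of $Y_\ga$, which meet at the points of $N$. Since $Y_\ga$ is smooth, $N$ meets no generic
geodesic. So $N$ is a union of geodesics.

Let generic geodesics tend to a generic geodesic $\ga_0$ of $N$. A subsequence of the curves
$Y_\ga$ converges to a cycle of degree at most $10$. This cycle contains the closure $B_0$ of the
twisted curve $L_{\ga_0(s)}$. The conjugate directions of $B_0$ are limits of null directions, so
$\deg B_0\geq6$ by Lemma~\ref{partners}(c).

The cycle also contains the closure $B_1$ of $L_1(s)=L_2(s)$, with multiplicity at least two. The
null directions of a nondegenerate conic trace lines, whereas $k_+$ does not. So $\deg B_1\geq3$.
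Whether or not $B_1=B_0$, the cycle has degree at least $12$. This is a contradiction.
\end{proof}

\subsection{Tangent conics}
For distinct unit vectors with $X_1\cdot X_2=1$, the two conics are tangent at $\nu=X_1-X_2$. This
point is the root of the first conic exactly when $X_1'\cdot X_2=0$.

\begin{lemma}\label{exists}
For generic real $x$, the curve $\Gamma_x$ has degree at least two. It has two distinct generic
points whose conics are tangent at a point that is the root of neither.
\end{lemma}

\begin{proof}
Suppose first that $\Gamma_x$ contains a line. By \eqref{nullcurve} it has the form
$X_1=e+tz$, with $z$ null. Then $z\cdot\bar z\neq0$, and $\Gamma_x$ also contains the different
line $X_2=\bar e+\tilde t\bar z$. The product $X_1\cdot X_2$ is affine in each of $t,\tilde t$,
with a nonzero coefficient of $t\tilde t$. So at least one of the equations $X_1\cdot X_2=\pm1$
defines a smooth hyperbola. At its generic point, $z\cdot X_2$ and $\bar z\cdot X_1$ are nonzero.

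Now take a component that is not a line. By \eqref{nullcurve}, $X''$ is orthogonal to $X$ and $X'$.
It is not null, since otherwise it would be parallel to $X'$. As $X'\cdot X'''=-X''\cdot X''\neq0$,
the component is not planar, and its degree is at least three.

For generic $X_1$ on the component, $X_1\cdot X-1$ vanishes to order exactly four at $X=X_1$. By
B\'ezout's theorem, the quadric $(X_1\cdot X)^2=X\cdot X$ meets the component at another point
$X_2$. This point moves with $X_1$. Otherwise the component would lie on the tangent cone, or the
tangent plane, of the null quadric at a fixed $X_2$, and \eqref{nullcurve} would make it a line.

Normalize $X_1\cdot X_2=1$ and differentiate. We see that $\nu$ is the root of both conics or of
neither. If it were the root of both, then $X_1'$ and $X_2'$ would be parallel to $\nu$. The
direction of $\nu$ would then be constant, and the component would be a line.
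\end{proof}

Call a regular admissible family simply a \emph{family}, and use indices to distinguish several of
them.

\begin{lemma}\label{three}
Suppose families $1$ and $2$ are conjugate to family $0$ at $\ga$, with the same non-null direction
$k$ and with distinct conics. Then $Q_1=Q_2$ and $c_1\neq c_2$. In suitable linear coordinates,
$$
C_1-C_2=p_1^2p_2,\qquad k=(1,0).
$$
\end{lemma}

\begin{proof}
Subtract the phase of family $0$, so that $b_0=c_0=d_0=0$. Distinct tangent conics have different
curvatures, so $c_1/b_1\neq c_2/b_2$. If $b_1\neq b_2$, then families $1$ and $2$ are conjugate,
and \eqref{quartic} holds for all three pairs. This gives
$$
0=(b_1-b_2)\Bigl(\frac{c_1^2}{b_1}-\frac{c_2^2}{b_2}\Bigr)-(c_1-c_2)^2
=-b_1b_2\Bigl(\frac{c_1}{b_1}-\frac{c_2}{b_2}\Bigr)^2,
$$
which is false. So $Q_1=Q_2$ and $c_1\neq c_2$. With \eqref{cubic}, this shows that $k$ is a simple
zero of the cubic $C_1-C_2$. The other two zeros coincide, since otherwise the critical point would
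be isolated, contrary to Lemma~\ref{isolated}.
\end{proof}

\begin{proposition}\label{impossible}
The tangency of Lemma~\ref{exists} cannot occur.
\end{proposition}

\begin{proof}
Let family $0$ be the skies of $\bbM$. Let families $1$ and $2$ be the two partners, extended to
the point of tangency by Lemma~\ref{root}. Let $F_i$ be the bundle of null directions of family
$i$. The manifolds $\hat\cK$ identify $F_0$, $F_1$ and $F_2$ locally, over $\cN$.

The equation $X_1\cdot X_2=1$ defines a smooth hypersurface $N$ in them. It is transversal to the
conics, because both $X_1$ and $X_2$ vary along it when $x$ is fixed. So $N$ cuts each sky of
family $i=1,2$ in a smooth curve, whose tangent $v_i$ differs from $k$.

On $N$, Lemma~\ref{three} gives a common plane $L_*=L_1=L_2$ and $\delta C=C_1-C_2=p_1^2p_2$. Up to
a constant,
\begin{equation}\label{polar}
\delta C(v,\cdot,\cdot)=2p_1p_2+m\,p_1^2\qquad\text{for }v=(1,m),
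\end{equation}
while $v=(0,1)$ gives the degenerate form $p_1^2$. Recall that $C_i(v,\cdot,\cdot)$ is the
derivative of $Q_i$ along the sky. There are two cases.

\smallskip
\emph{Case 1: $N$ is a union of geodesics.}
Then $v_1=v_2=v$. The two lifts of $v$ to $N$ differ by a vector along the geodesic. So
$\delta C(v,\cdot,\cdot)$ is a multiple of the nondegenerate form $L_*'$. By \eqref{polar},
$v=(1,m)$ with $m\neq0$, and $L_*'$ is proportional to $2p_1p_2+mp_1^2$. Thus the double zero of
$\delta C$ is null, while its simple zero $k$ and the direction $v$ are not.

The forms $\Psi_\pm$ of family $1$ do not vanish identically, since $Y_\ga$ lies in no cone. As $v$
is not null, they are nonzero at a generic point of $N$. So the curve $L_*(s)$ along a generic
geodesic of $N$ is twisted. Let $B$ be its Zariski closure, and let $\hat B$ be the closure of the
curve of pairs of jets $(z_1(s),z_2(s))$. The function $E$ is locally bounded on all these jets.

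By \eqref{cubic}, the direction of every generic partner of $L_*(s)$ in $B$ is a zero of
$\delta C$. So at most one such direction is null, and at most one is non-null. By
Lemma~\ref{partners}, $B$ is a curve and there is a partner with direction $k$.

Lift this partner to a generic point $(\tilde z_1,\tilde z_2)$ of $\hat B$. The direction $k$ is
non-null there too, so it is the simple zero of $\tilde C_1-\tilde C_2$. Hence
$\tilde c_1\neq\tilde c_2$. Varying $s$ gives a simple zero of the determinant, so \eqref{quartic}
holds for all four pairs $(z_i,\tilde z_j)$. The alternating sum of these four equations is
$(c_1-c_2)(\tilde c_1-\tilde c_2)=0$, a contradiction.

\smallskip
\emph{Case 2: $N$ is generically transversal to the geodesics.}
Then $N$ is a local section over $\cN$, and we may take $\ga$ generic. Let $t_i$ be a parameter
along the geodesics of $F_i$ that vanishes on $N$. Let $\tau_i$ be its differential on the sky, so
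that $v_i=\ker\tau_i$. Since $Q_1=Q_2$ on $N$,
$$
\delta C(v,\cdot,\cdot)=\tau_1(v)L_1'-\tau_2(v)L_2'.
$$
Put $v=v_1$ and $v=v_2$, and use \eqref{polar}. We find $v_i=(1,m_i)$ with $m_1,m_2$ distinct and
nonzero, and
$$
L_1'\sim2p_1p_2+m_2\,p_1^2,\qquad L_2'\sim2p_1p_2+m_1\,p_1^2 .
$$
So $(0,1)$ is null for both families, and $v_2$ is non-null for family $1$. The numbers
$2m_1+m_2$ and $2m_2+m_1$ are not both zero. After relabeling, $v_2$ is non-null for family $2$ as
well.

The non-null partners of the points of $F_i$ form finitely many branches. Near a generic point of
$N$ these are Puiseux series in $t_i$, so each has a limit plane and a limit direction on $N$. One
branch is family $0$. Since $\deg\Gamma_x\geq2$, a generic point of $\cY$ has at least two distinct
non-null conjugate directions. We claim the following.
\begin{itemize}
\item[$(*)$] If a branch on $F_i$ has a limit direction other than $v_i$, then its limit plane is
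not $L_*$, and its direction field is that of family $0$. In particular its limit direction is $k$.
\end{itemize}

The integral curves of such a branch cross $N$. By Lemma~\ref{canal} they are arcs of smooth
conics, so the limit direction is non-null. The crossing point is not the root, because a curve of
roots is tangent to the conics. By Lemma~\ref{root}, the branch extends across $N$ as a family $3$
conjugate to $L_*$. Its direction is a zero of $\delta C$, by \eqref{cubic}, and so it equals $k$.

Suppose families $3$ and $0$ cut different conics on the sky of family $i$. Lemma~\ref{three} then
gives $Q_3=Q_0$ and $c_3\neq c_0$. The alternating sum of \eqref{quartic} over the pairs
$(0,1),(0,2),(3,1),(3,2)$ gives $(c_0-c_3)(c_1-c_2)=0$, which is false. So the two conics agree at
all nearby points of $N$. They fill an open set, and $(*)$ follows.

As there are two distinct direction fields, some branch on $F_2$ has limit direction $v_2$. Let
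$L_\infty\in Y_\ga$ be its limit plane.

Suppose $L_\infty\neq L_*$. The partners of $L_1(t)$ are cut out on $Y_\ga$ by a moving hyperplane,
so some of them tend to $L_\infty$ as $t\to0$. They form a non-null branch on $F_1$ with limit
direction $v_2$. Since $v_2$ is neither $v_1$ nor $k$, this contradicts $(*)$.

Suppose $L_\infty=L_*$. Write the partner of $Q_2(t)$ as $Q_2(t)+\rho\ell^2$. Here $\rho\to0$, and
$\ell$ tends to a linear form with kernel $v_2$. Write
$Q_2(\tilde t)-Q_2(t)=(\tilde t-t)R$, where $R$ is close to $L_2'$. Since $v_2$ is non-null, the
equation
$$
\tilde t-t=\rho\,R^{-1}(\ell,\ell)
$$
has a small solution $\tilde t\neq t$. The same partner is then conjugate to $Q_2(\tilde t)$, with
direction $R^{-1}\ell$. The parameter $\tilde t$ is not identically zero, because $Y_\ga$ lies in
no cone. So we obtain a non-null branch on $F_2$ with limit plane $L_*$. Its limit direction is
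orthogonal to $v_2$, hence different from $v_2$. This again contradicts $(*)$.
\end{proof}

\section{Self-duality and the Wodzicki residue}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{residue} shows that (i) and (ii) are equivalent. Under (i), by (H2), and also under
(iii), we have $q=\Sc/6$ and the Bach tensor vanishes.

Near any point the equation $Pf=0$ has a positive solution, so $g$ is locally conformal to a
scalar-flat metric. For that metric the Bach equation says that the Laplacian of the Ricci tensor
is a quadratic expression in the curvature. In harmonic coordinates this is an elliptic system with
analytic coefficients, so the metric is analytic \cite{Mo}. By Lemma~\ref{residue} we may work with
these analytic metrics.

If (iii) holds, Proposition~\ref{sufficient} gives (i), after a change of orientation if needed.

Assume (i), and suppose that neither $W^+$ nor $W^-$ vanishes identically in one of these
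neighborhoods. Then $r=1$ by Proposition~\ref{curve}, and $\Gamma_x$ is not empty by
Proposition~\ref{nonempty}. Lemma~\ref{exists} produces a tangency, which
Proposition~\ref{impossible} excludes. So $W^+$ or $W^-$ vanishes on some open set. By local
analyticity, the set of points near which it vanishes is closed as well as open. Since $M$ is
connected, (iii) follows.
\end{proof}

\begin{remark}
Positivity of the metric is used for analyticity, and to know that conjugation fixes no point and
no line of a sky. Some such hypothesis is needed, because Lorentzian plane waves are logarithm-free
while both halves of their Weyl tensor are nonzero. We make no claim about operators with first
order terms.
\end{remark}

We close with the four-dimensional counterpart of Ponge's characterization of the sphere \cite{Po}.

\begin{proposition}
Let $M$ be a closed, simply connected Riemannian four-manifold of signature zero. Its conformal
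Laplacian is logarithm-free if and only if $M$ is conformally equivalent to the round sphere.
\end{proposition}

\begin{proof}
The signature is a nonzero multiple of $\int(|W^+|^2-|W^-|^2)$. So if one half of the Weyl tensor
vanishes, both do. Apply Theorem~\ref{main} and Kuiper's theorem \cite{Ku} that a closed, simply
connected, conformally flat manifold is conformally a sphere.
\end{proof}

\end{document}
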